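\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[UKenglish]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Interior points of general self-affine sets]{Interior points and digit frequencies for general self-affine sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

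\begin{abstract}
We give a criterion for non-empty interior that applies to arbitrary self-affine sets in $\R^d$. Let $D_+$ and $D_-$ be the largest and the smallest factor by which the defining maps scale volume. We prove that if $D_++(D_-/2)^s\geq 1$, where $s$ depends only upon $d$, then the attractor has non-empty interior unless it lies in an algebraic hypersurface. No commutativity, separation or genericity is assumed, and only one of the maps has to be a weak contraction. For two maps it follows that, apart from the algebraic obstruction, the necessary condition $|\det A_1|+|\det A_2|\geq 1$ becomes sufficient once the determinants are raised to a power depending only upon $d$.

We also obtain versions, in every dimension and for non-commuting maps, of theorems of Baker on vertical fibres and on digit frequencies.
\end{abstract}

\maketitle

\section{Introduction}

Let $\beta>1$ and consider the numbers $\sum_{i\geq1}\epsilon_i\beta^{-i}$ with digits $\epsilon_i\in\{-1,1\}$. They fill an interval if $\beta\leq 2$ and form a Cantor set if $\beta>2$. Here a comparison of lengths decides whether there is an interior point. This paper concerns the corresponding question in higher dimensions.

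By an \emph{affine iterated function system} (IFS) we mean a finite collection $\Phi=\{f_i(x)=A_ix+b_i\}_{i=1}^m$ of invertible affine maps of $\R^d$ that are contractions for a common norm. Its \emph{attractor} is the unique non-empty compact set with $\Lambda=\bigcup_i f_i(\Lambda)$, see \cite{Hut}. For a word $w=i_1\cdots i_k$ we write $f_w=f_{i_1}\circ\cdots\circ f_{i_k}$. A sequence $(i_k)$ is a \emph{coding} of $x$ if $f_{i_1\cdots i_k}(0)\to x$. Codings generalise expansions in non-integer bases, and $\Lambda$ is the set of points that have one.

If $\sum_i|\det A_i|<1$ then $\Lambda$ has zero volume. One would like to know that $\Lambda$ has interior points once the determinants are large enough. Results of this kind have been available for typical parameters, for certain families with commuting linear parts, and for similarities whose rotations have a spectral gap. Our aim is to prove such a result for all systems.

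A point belongs to $\Lambda$ precisely when the maps $f_i^{-1}$ can be applied to it indefinitely, in some order, so that its orbit stays bounded. Finding interior points is therefore a steering problem. When the $A_i$ differ, each choice of digit alters the effect of all later choices. We handle this by steering in the affine group instead of in $\R^d$.

\section{Statement of results}

\subsection{Self-affine sets with non-empty interior}
Suppose first that the $A_i$ have norm less than $1/2$. For almost every choice of translations, $\Lambda$ has positive volume if $\sum_i|\det A_i|>1$ \cite{JPS}. Feng and Feng \cite{FF} gave conditions under which it almost surely has non-empty interior, for instance that the $A_i$ commute and $\sum_i|\det A_i|^2>1$. See also \cite{Shm}. Results on the dimension of individual self-affine sets, such as \cite{HR,LPZ,Rap}, place conditions on the overlaps and do not produce interior points.

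For individual systems, the case of two maps with the same linear part has received the most attention \cite{Gun,DJK,HS1,HS2}. Hare and Sidorov \cite{HS3} proved the following.

\begin{theorem}[Hare and Sidorov]\label{HS}
Let $\Phi=\{Ax-u,Ax+u\}$, where $u$ is a cyclic vector for $A$. If $|\det A|\geq 2^{-1/d}$ then $\Lambda$ has non-empty interior.
\end{theorem}

Their proof writes $\Lambda$ as a sum of connected sets, which relies on the linear parts being equal. Baker \cite{Bak} treated a planar family with two different diagonal matrices, and planar commuting pairs were considered in \cite{HS4}. For similarities in dimension at least three, interior points follow from work of Lindenstrauss and Varj\'u \cite{LV}, provided that the rotations have a spectral gap and the ratios are close to $1$ in terms of that gap.

In general there is an obstruction that no condition on determinants can remove. A self-affine set may lie in an \emph{algebraic hypersurface}, by which we mean the zero set of a non-zero real polynomial. An arc of a parabola is an example, see \cite{BK,FK} and Section \ref{examples}. Our main result says that there is no other obstruction as soon as one map contracts weakly enough. Let
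$$D_+=\max_i|\det A_i|,\qquad D_-=\min_i|\det A_i|,\qquad s=s(d)=300(d+1)^{11}.$$
The \emph{Zariski closure} of a subset of $\R^d$ is the smallest real algebraic set containing it.

\begin{theorem}\label{main}
Let $\Phi$ be an affine IFS on $\R^d$ such that
\begin{equation}\label{hyp}
D_++(D_-/2)^{s}\geq 1.
\end{equation}
Then the following hold.
\begin{enumerate}
\item $\Lambda$ has non-empty interior if and only if it does not lie in an algebraic hypersurface.
\item The Zariski closure $\cZ$ of $\Lambda$ is an analytic submanifold of $\R^d$, and $\Lambda$ is the closure of its interior relative to $\cZ$. In particular $\dim_H\Lambda$ is an integer.
\item If $\Lambda$ has non-empty interior, then some fixed ball lies in the attractor of every family of contractions $\{\tilde f_i\}_{i=1}^m$, affine or not, that is sufficiently close to $\Phi$ in the uniform norm on the $1$-neighbourhood of $\Lambda$.
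\end{enumerate}
\end{theorem}

Condition \eqref{hyp} involves nothing but two determinants. It does not depend upon the number of maps, or upon how close $\Phi$ is to a degenerate system. It holds in particular if $|\det A_i|\geq 1-4^{-s}$ for all $i$. For two maps it can be compared directly with the volume bound.

\begin{corollary}\label{two}
For every $d$ there exists $t=t(d)$ with the following property. Let $\Lambda$ be the attractor of an affine IFS $\{f_1,f_2\}$ on $\R^d$, and suppose that $\Lambda$ does not lie in an algebraic hypersurface. If
$$|\det A_1|^t+|\det A_2|^t\geq 1$$
then $\Lambda$ has non-empty interior.
\end{corollary}

With $t=1$ this inequality is necessary, and with $A_1=A_2$ and $t=d$ it is the hypothesis of Theorem \ref{HS}. Our exponents are very large, and we do not determine the best ones. In many cases the algebraic hypothesis is easy to check.

\begin{corollary}\label{classes}
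Suppose that \eqref{hyp} holds. Then $\Lambda$ has non-empty interior in each of the following cases.
\begin{enumerate}
\item $d=2$ and $\Lambda$ lies in no line or parabola.
\item The $A_i$ commute, or are all similarities, and $\Lambda$ lies in no hyperplane.
\item The $A_i$ have no common invariant subspace other than $\{0\}$ and $\R^d$, and $\Lambda$ is not a single point.
\end{enumerate}
\end{corollary}

\subsection{Vertical fibres}
Let $\beta>1$ and let $\{f_{-1},f_1\}$ be an affine IFS on $\R^d$ with attractor $\Lambda$. Let $\Lambda_\beta\subseteq\R\times\R^d$ be the attractor of the maps
$$S_i(x,y)=\Big(\frac{x+i}{\beta},f_i(y)\Big),\qquad i\in\{-1,1\},$$
and let $\Lambda_\beta^x=\{y:(x,y)\in\Lambda_\beta\}$. For $d=1$ and $\beta<\frac{1+\sqrt5}{2}$, Baker \cite[Theorem 2.8]{Bak} showed that all fibres except the two extreme ones contain an interval when the vertical ratios are close to $1$. At the end of his paper he raised the possibility of an extension to three or more dimensions. We give such an extension.

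\begin{theorem}\label{fibres}
Let $\beta\in(1,\frac{1+\sqrt5}{2})$ and $d\geq1$. There exists $c=c(\beta,d)>0$ with the following property. Suppose that $A_{-1}$ and $A_1$ are within $c$ of the identity in the Euclidean operator norm, and that $\Lambda$ does not lie in an algebraic hypersurface. Then $\Lambda_\beta^x$ has non-empty interior in $\R^d$ for every $x\in(\frac{-1}{\beta-1},\frac1{\beta-1})$, and $\Lambda_\beta$ has non-empty interior in $\R^{d+1}$.
\end{theorem}

The hypothesis on $\Lambda$ is necessary, since every fibre is contained in $\Lambda$. The range of $\beta$ cannot be enlarged, because for larger $\beta$ some of these fibres are countable \cite[Remark 7.1]{Bak}.

\subsection{Digit frequencies}
A coding has \emph{frequency vector} $p=(p_1,\ldots,p_m)$ if each digit $i$ occurs in it with limiting frequency $p_i$. For expansions in a base below the golden ratio, Baker \cite[Theorem 2.1]{Bak} proved that every interior point realises all frequency vectors near $(1/2,1/2)$, and also has an expansion with no frequency vector. The following is a counterpart for general systems.

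\begin{theorem}\label{freq}
Let $d\geq1$ and $\varepsilon>0$. There exists $c=c(d,\varepsilon)>0$ with the following property. Suppose that $D_-\geq1-c$ and that $\Lambda$ does not lie in an algebraic hypersurface. Then there is an open set $O\subseteq\R^d$ with closure $\Lambda$ such that every $x\in O$ has
\begin{enumerate}
\item a coding with frequency vector $p$, for every probability vector $p$ with $\min_ip_i\geq\varepsilon$;
\item a coding that has no frequency vector.
\end{enumerate}
\end{theorem}

We briefly describe the method. A weak contraction has a power close to the identity, and the iterates of this power imitate a flow. We insert this flow at several places in a fixed word. By varying the flow times we can cancel any small error in the Lie group generated by the conjugates of the flow. The times must be integers, so a new error appears, and we need it to be smaller than the old one. The difficulty is that some directions in the group may be generated arbitrarily inefficiently. We therefore measure errors in a norm built from the system itself, and prove that all relevant constants in this norm are bounded in terms of $d$ and $D_-$.

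Several ingredients have earlier sources. The covering argument is standard, and underlies the blenders of Bonatti and D\'iaz \cite{BD}. Gaining one direction at a time is Krener's argument from control theory \cite{Kre}. Balls adapted to a family of vector fields go back to Nagel, Stein and Wainger \cite{NSW}. Lemma \ref{bochi} is a form of an inequality of Bochi \cite{Boc}. For Theorem \ref{fibres} we also use Baker's method of steering $\beta$-expansions.

Section \ref{prelim} collects some lemmas, and Section \ref{steering} contains the steering proposition on which all of our theorems rest. Theorem \ref{main} and its corollaries are proved in Section \ref{interior}, and Theorems \ref{fibres} and \ref{freq} in Section \ref{applications}. We end with examples and questions.

\section{Preliminaries}\label{prelim}

Throughout, $n=d+1$ and $N=n^2$. We identify $x\in\R^d$ with $(x,1)\in\R^n$, and the map $Ax+b$ with the matrix $\left(\begin{smallmatrix}A&b\\0&1\end{smallmatrix}\right)$. An \emph{affine vector field} is an $n\times n$ matrix $Z$ whose last row is zero. Its value at $x$ is $Zx\in\R^d\times\{0\}$, and $e^Z$ is an affine map. We write $\Ad(g)Z=gZg^{-1}$ and $\ad(Y)Z=[Y,Z]$. Whenever a space has a norm, we use the same symbol for the norm of operators on that space.

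\begin{lemma}\label{cover}
Let $V\subseteq\R^d$ be bounded. If every point of $V$ lies in $f_w(V)$ for some non-empty word $w$, then $V\subseteq\Lambda$.
\end{lemma}

\begin{proof}
Each $x\in V$ lies in $f_w(V)$ for arbitrarily long words $w$. Since $f_w(\Lambda)\subseteq\Lambda$ and the diameter of $f_w(V\cup\Lambda)$ tends to zero, $x$ is at distance zero from $\Lambda$.
\end{proof}

The next three lemmas hold for an arbitrary norm, with constants that do not depend upon it. This will be essential.

\begin{lemma}\label{inverse}
Let $T$ be an invertible operator on a $k$-dimensional real normed space. Then $\|T^{-1}\|\leq k\|T\|^{k-1}/|\det T|$.
\end{lemma}

\begin{proof}
We may assume that $\|T\|=1$. Let $C$ be the unit ball and $t=1/\|T^{-1}\|\leq1$. There is a functional $\varphi$ of norm $1$ with $\|\varphi\circ T\|=t$, so $T(C)\subseteq C\cap\{|\varphi|\leq t\}$. Choose $v\in C$ with $\varphi(v)=1$. Then $C\cap\{\varphi\geq t\}$ contains $tv+(1-t)(C\cap\{\varphi\geq0\})$. By symmetry and a comparison of volumes, $|\det T|\leq1-(1-t)^k\leq kt$.
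\end{proof}

\begin{lemma}\label{bochi}
Let $\|\cdot\|$ and $|\cdot|$ be two norms on a $k$-dimensional real vector space. If the operators $T_1,\ldots,T_k$ satisfy $\|T_i\|\leq1$ and $|T_i|\leq 1/(8k^3)$, then $\|T_1\cdots T_k\|\leq1/2$.
\end{lemma}

\begin{proof}
Put $\epsilon=1/(8k^3)$. By John's theorem there are Euclidean norms with $\|v\|\leq\|v\|_2\leq\sqrt k\|v\|$ and $|v|\leq|v|_2\leq\sqrt k|v|$. Choose a basis $v_1,\ldots,v_k$ that is orthonormal for $\|\cdot\|_2$ and orthogonal for $|\cdot|_2$, ordered so that $|v_1|_2\leq\cdots\leq|v_k|_2$. The entries of $T_i$ in this basis satisfy
$$|(T_i)_{ab}|\,|v_a|_2\leq|T_iv_b|_2\leq\sqrt k\,\epsilon\,|v_b|_2 .$$
So the entries with $a\geq b$ have modulus at most $\sqrt k\,\epsilon$. Let $E_i$ be the matrix formed by these entries. Then $\|E_i\|\leq k^2\epsilon$, and $T_i-E_i$ is strictly upper triangular. Hence $(T_1-E_1)\cdots(T_k-E_k)=0$. Expanding this product gives
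$$\|T_1\cdots T_k\|\leq(1+k^2\epsilon)^k-1\leq e^{1/8}-1<1/2.\qedhere$$
\end{proof}

\begin{lemma}\label{bch}
Let $\n$ be a Lie algebra of matrices with a norm such that $\|[Z,Z']\|\leq P\|Z\|\|Z'\|$. Let $Z_1,\ldots,Z_l\in\n$ satisfy $\sigma:=\sum_j\|Z_j\|\leq1/(2P)$. Then $e^{Z_1}\cdots e^{Z_l}=e^Z$, where $Z\in\n$ depends continuously upon the $Z_j$ and
$$\Big\|Z-\sum_jZ_j\Big\|\leq P\sigma^2,\qquad\|Z\|\leq2\sigma.$$
\end{lemma}

\begin{proof}
Let $U:[0,\sigma]\to\n$ equal $Z_j/\|Z_j\|$ on consecutive intervals of length $\|Z_j\|$. Let $\psi(z)=z/(1-e^{-z})$, and solve
$$Z'(t)=\psi(\ad Z(t))U(t),\qquad Z(0)=0$$
in $\n$. The $j$-th Taylor coefficient of $\psi$ has modulus at most $2^{-j}$. So $\|Z'(t)-U(t)\|\leq P\|Z(t)\|$ as long as $P\|Z(t)\|\leq1$. It follows that the solution exists on $[0,\sigma]$ and satisfies $\|Z(t)\|\leq2t$. Integrating gives the stated bounds for $Z=Z(\sigma)$. The formula for the derivative of the exponential gives $(e^{Z(t)})'=e^{Z(t)}U(t)$, so $e^{Z(\sigma)}$ is the required product. Continuity follows from the continuous dependence of solutions upon parameters.
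\end{proof}

The last lemma identifies the manifold in which we shall find an open set. We use standard facts about real algebraic sets from \cite[Sections 2.8 and 3.3]{BCR}. A semialgebraic set has the same dimension as its Zariski closure. The singular points of an irreducible algebraic set of dimension $k$ form a proper algebraic subset, and the remaining points form an analytic manifold of dimension $k$.

\begin{lemma}\label{algebraic}
Let $\Phi$ be an affine IFS, and let $\cZ$ be the Zariski closure of its attractor $\Lambda$. Let $W$ be an invertible affine map whose linear part has spectral radius less than $1$, and let $x_0$ be its fixed point. Let $\n$ be a Lie algebra of affine vector fields that is invariant under $\Ad(W)$ and every $\Ad(f_i)$. Suppose that the group $H$ generated by $\exp\n$ contains a contraction, and that $e^Zx_0\in\Lambda$ for all small $Z\in\n$. Then the following hold.
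\begin{enumerate}
\item $\cZ$ is the smallest non-empty $H$-invariant algebraic set.
\item The space $\n^-=\{Z\in\n:\Ad(W^j)Z\to0\}$ consists of nilpotent matrices, and $\n^-x_0=\n x_0$. The set $\cZ$ is irreducible and is the Zariski closure of $\exp(\n^-)x_0$.
\item $\cZ$ is an analytic submanifold whose tangent space at each $z\in\cZ$ is $\n z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_1$ be the fixed point of a contraction in $H$. Every non-empty closed $H$-invariant set contains $x_1$. So the Zariski closure $\cZ_1$ of $Hx_1$ is the smallest non-empty $H$-invariant algebraic set. Each $f_i$ normalises $H$, and hence $f_i(\cZ_1)=\cZ_1$. It follows that $\Lambda\subseteq\cZ_1$. In particular $x_0\in\cZ_1$, so $\cZ_1$ is also the Zariski closure of $Hx_0$. If a polynomial $F$ vanishes on $\Lambda$, then the analytic function $h\mapsto F(hx_0)$ vanishes near the identity of the connected Lie group $H$, and hence everywhere. Thus $\cZ=\cZ_1$, which proves (1).

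The space $\n^-$ is a subalgebra. Its elements are nilpotent, because conjugation preserves eigenvalues. By Engel's theorem $\exp(\n^-)$ is a Lie group, and $Z\mapsto e^Zx_0$ is a polynomial map on $\n^-$. Write $\n=\n^-\oplus\n'$, where $\n'$ is $\Ad(W)$-invariant and all eigenvalues of $\Ad(W)$ on $\n'$ have modulus at least $1$. The map $Z\mapsto Zx_0$ intertwines $\Ad(W)$ with the linear part of $W$, so it vanishes on $\n'$. Therefore $\n^-x_0=\n x_0$. Let $k$ be the dimension of this space.

The orbits $\exp(\n^-)x_0\subseteq Hx_0$ both have dimension $k$, so the first is open in the homogeneous space $Hx_0$. By analyticity again, they have the same Zariski closure. The first orbit is a polynomial image of a vector space. Hence $\cZ$ is irreducible and has dimension $k$. This proves (2).

Finally, the singular set of $\cZ$ and the set $\{z\in\cZ:\dim\n z<k\}$ are proper $H$-invariant algebraic subsets of $\cZ$. Both are empty by (1), which proves (3).
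\end{proof}

\section{Steering in a matrix group}\label{steering}

In this section $|\cdot|$ is the operator norm on $n\times n$ matrices associated with an arbitrary norm on $\R^n$. Given $K\geq2N$ we put
\begin{equation}\label{constants}
P=K^{15N^4},\qquad r=P^{-4}.
\end{equation}

\begin{proposition}\label{steer}
Let $\cY$ be a finite set of $n\times n$ matrices, not all zero, and let $\cG$ be a finite set of invertible $n\times n$ matrices. Suppose that
$$|Y|\leq K^{-2},\qquad e^Y\in\cG,\qquad|\Ad(g^{\pm1})|\leq K$$
for all $Y\in\cY$ and $g\in\cG$. Let $\n$ be the smallest vector space that contains $\cY$ and is invariant under $\Ad(g)$ for all $g\in\cG$. Then $\n$ is a Lie algebra. Moreover there are a norm $\|\cdot\|$ on $\n$, and a product $W=g_1\cdots g_l$ with $g_i\in\cG$ and $1\leq l\leq N^2$, with the following properties.
\begin{enumerate}
\item For all $Y\in\cY$, $g\in\cG$ and $Z,Z'\in\n$ we have
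$$\|Y\|\leq1,\qquad\|\Ad(g^{-1})\|\leq P,\qquad\|[Z,Z']\|\leq P\|Z\|\|Z'\|.$$
\item Let $Z\in\n$ with $\|Z\|\leq r$. Then there are matrices $g_1',\ldots,g_l'$ as follows. For each $i$, either $g_i'=g_i$, or $g_i=e^Y$ and $g_i'=e^{tY}$ for some $Y\in\cY$ and $t\in[1/2,2]$. Whenever $h_i=g_i'e^{E_i}$ with $E_i\in\n$ and $\|E_i\|\leq\eta\leq P^{-3}$, we have
\begin{equation}\label{steer equation}
e^ZW=h_1\cdots h_l\,e^{Z'}\quad\text{for some }Z'\in\n\text{ with }\|Z'\|\leq P^2\eta.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $k=\dim\n\leq N$. Put $L=K^{5N}$ and $M=L^{N^2}$, so that $P=M^{3N}$. We identify a word $u$ in the alphabet $\cG$ with the corresponding product, and write $\len(u)$ for its length. The empty word is allowed.
\medskip

\noindent\textbf{Step 1. The norm.} Let $B$ be the closed convex hull of the vectors
\begin{equation}\label{generators}
\pm K^{-4\len(u)}\Ad(u)Y,\qquad u\text{ a word in }\cG,\quad Y\in\cY.
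\end{equation}
This set is bounded and symmetric, and it spans $\n$. Let $\|\cdot\|$ be the norm with unit ball $B$. By construction $\|Y\|\leq1$ and $\|\Ad(g)\|\leq K^4$. All eigenvalues of $\Ad(g)$ have modulus at least $1/K$, so Lemma \ref{inverse} gives
\begin{equation}\label{Ad bound}
\|\Ad(g^{-1})\|\leq kK^{4(k-1)}K^k\leq L.
\end{equation}

The operators $K^{-4}\Ad(g)$ on $\n$ have norm at most $1$ for $\|\cdot\|$, and at most $K^{-3}\leq1/(8k^3)$ for $|\cdot|$. By Lemma \ref{bochi}, the vectors \eqref{generators} with $\len(u)\geq N$ lie in $\frac12B$. A functional of norm $1$ has supremum $1$ on the vectors \eqref{generators}, and so attains it at one of the finitely many with $\len(u)<N$. This has two consequences.
\begin{itemize}
\item[(a)] $B$ is the convex hull of the vectors \eqref{generators} with $\len(u)<N$.
\item[(b)] For every proper subspace of $\n$ there are $Y\in\cY$ and a word $u$ with $\len(u)<N$ such that $\Ad(u)Y$ is at distance at least $1$ from that subspace.
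\end{itemize}
For (b) one takes a functional of norm $1$ that vanishes on the subspace.
\medskip

\noindent\textbf{Step 2. The bracket.} Let $Y\in\cY$ and $T=\Ad(e^Y)-I=e^{\ad Y}-I$. Then $|T|\leq4K^{-2}\leq1/(4N)$ and
$$\ad Y=\sum_{j\geq1}\frac{(-1)^{j-1}}{j}T^j.$$
Since $T$ preserves $\n$, so does $\ad Y$. Restrict $T$ to $\n$ and put $a_j=2^j\|T^j\|$. For $j<k$ we have $a_j\leq(4K^4)^{N-1}\leq L$. The eigenvalues of $T$ have modulus at most $1/(4N)$. So for $j\geq k$ the Cayley--Hamilton theorem gives
$$a_j\leq\sum_{i=1}^k\binom ki(2N)^{-i}a_{j-i}\leq(e^{1/2}-1)\max_{i<j}a_i.$$
Hence $a_j\leq L$ for all $j$, and
\begin{equation}\label{ad bound}
\|\ad Y\|\leq L.
\end{equation}
Now $\ad(\Ad(u)Y)=\Ad(u)\,\ad(Y)\,\Ad(u)^{-1}$. By \eqref{Ad bound} and \eqref{ad bound}, if $Z$ is one of the vectors \eqref{generators} with $\len(u)<N$, then $\ad Z$ preserves $\n$ and $\|\ad Z\|\leq L^N\leq P$. By (a) the same holds for all $Z\in B$. So $\n$ is a Lie algebra, and (1) is proved.
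\medskip

\noindent\textbf{Step 3. The word.} Let $p_0$ be the empty word. For $j=1,\ldots,k$ we choose a word $u_j$ with $\len(u_j)<N$ and an element $Y_j\in\cY$, and put
$$Z_j=\Ad(p_{j-1}u_j)Y_j,\qquad p_j=p_{j-1}u_je^{Y_j}.$$
The choice is made by applying (b) to the subspace $\Ad(p_{j-1})^{-1}\operatorname{span}(Z_1,\ldots,Z_{j-1})$. Each $p_j$ has length at most $N^2$. Therefore
$$\|Z_j\|\leq M,\qquad\operatorname{dist}\big(Z_j,\operatorname{span}(Z_1,\ldots,Z_{j-1})\big)\geq1/M.$$
In particular the $Z_j$ form a basis of $\n$. If $U=\sum_j\tau_jZ_j$, then $|\tau_k|\leq M\|U\|$ and $\|U-\tau_kZ_k\|\leq2M^2\|U\|$. Repeating this argument gives $\sum_j|\tau_j|\leq NM(2M^2)^{N-1}\|U\|\leq M^{2N}\|U\|$. Hence
\begin{equation}\label{coefficients}
\sum_j|\tau_j|\leq P\|U\|,\qquad\sum_j\|\tau_jZ_j\|\leq P\|U\|.
\end{equation}
Let $W=p_k$, and let $g_1,\ldots,g_l$ be the letters of this word. Since $p_{j-1}u_je^{(1+\tau_j)Y_j}=e^{\tau_jZ_j}p_j$, induction gives
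\begin{equation}\label{identity}
u_1e^{(1+\tau_1)Y_1}\cdots u_ke^{(1+\tau_k)Y_k}=e^{\tau_1Z_1}\cdots e^{\tau_kZ_k}\,W.
\end{equation}
\smallskip

\noindent\textbf{Step 4. Cancelling the error.} Let $U=\sum_j\tau_jZ_j$ with $\|U\|\leq2r$. By \eqref{coefficients} and Lemma \ref{bch} we have $e^{\tau_1Z_1}\cdots e^{\tau_kZ_k}=e^{F(U)}$, where $F$ is continuous and
$$\|F(U)-U\|\leq P(2Pr)^2\leq r.$$
Let $\|Z\|\leq r$. The map $U\mapsto Z+U-F(U)$ sends $2rB$ into itself. By Brouwer's theorem it has a fixed point, and at this point $F(U)=Z$. The corresponding coefficients satisfy $\sum_j|\tau_j|\leq2P^{-3}$. Let $g_1',\ldots,g_l'$ be the factors on the left of \eqref{identity}, with each $u_j$ split into its letters. Then $g_1'\cdots g_l'=e^ZW$.

Finally let $h_i=g_i'e^{E_i}$ be as in (2). Moving the errors to the right gives
$$h_1\cdots h_l=e^ZW\,e^{E_1'}\cdots e^{E_l'},\qquad E_i'=\Ad(g_{i+1}'\cdots g_l')^{-1}E_i.$$
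By \eqref{Ad bound} and \eqref{ad bound} we have $\|E_i'\|\leq M\exp(L\sum_j|\tau_j|)\,\eta\leq2M\eta$. Thus $\sum_i\|E_i'\|\leq P\eta\leq P^{-2}$. By Lemma \ref{bch} the product of the $e^{E_i'}$ equals $e^{-Z'}$ with $\|Z'\|\leq2P\eta\leq P^2\eta$. This proves \eqref{steer equation}.
\end{proof}

\section{Self-affine sets with non-empty interior}\label{interior}

We first express Proposition \ref{steer} in terms of words in the maps of an IFS. The constants $P$ and $r$ are always given by \eqref{constants}.

\begin{lemma}\label{words}
Let $\Phi$ be an affine IFS whose attractor lies in no hyperplane. Let $K\geq2N$, let $R\geq P^3$ be an integer, and put $Q=(3K^3R)^N$. Let $\cF$ be a finite set of non-empty words that contains every digit. Suppose that
$$|\det A_1|^Q\geq1/2\qquad\text{and}\qquad|\det f_v|\geq n/K\quad\text{for all }v\in\cF.$$
Then there are a normed Lie algebra $\n$ of affine vector fields, a non-empty word $w_0$, and a finite set $\cW$ of non-empty words, with the following properties.
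\begin{enumerate}
\item Some positive power of $f_1$ lies in $\exp\n$. For $v\in\cF$ the algebra $\n$ is invariant under $\Ad(f_v)$, and $\|\Ad(f_v^{-1})\|\leq P$.
\item The word $w_0$ is a concatenation of at most $N^2$ words, each of which belongs to $\cF$ or consists of at most $QR$ copies of the digit $1$. Every $w\in\cW$ is obtained from $w_0$ by inserting and deleting copies of the digit $1$.
\item If $Z\in\n$ and $\|Z\|\leq r$, then $e^Zf_{w_0}=f_we^{Z'}$ for some $w\in\cW$ and some $Z'\in\n$ with $\|Z'\|\leq P^2/R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give $\R^n$ the norm whose unit ball is the convex hull of $\pm(\Lambda\times\{1\})$. Every $f_w$ maps $\Lambda$ into itself, so $|f_w|\leq1$. By Lemma \ref{inverse} we have $|f_w^{-1}|\leq n/|\det f_w|$. In particular $|\Ad(f_v^{\pm1})|\leq K$ for $v\in\cF$.

Let $\delta=1/(K^3R)$. A $\delta$-separated subset of the unit ball of an $N$-dimensional normed space has at most $(3/\delta)^N=Q$ elements. So there are integers $0\leq i<j\leq Q$ with $|f_1^j-f_1^i|\leq\delta$. With $q=j-i$ we obtain
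$$|f_1^q-I|\leq|f_1^{-i}|\,\delta\leq2n\delta.$$
The logarithmic series now defines an affine vector field $X$ with $e^X=f_1^q$ and $|X|\leq4n\delta\leq K^{-2}/R$. It is non-zero because $f_1$ is a contraction.

Put $Y=RX$, and apply Proposition \ref{steer} to $\cY=\{Y\}$ and $\cG=\{e^Y\}\cup\{f_v:v\in\cF\}$. This gives (1). Representing $e^Y$ by $qR$ copies of the digit $1$, we have $W=f_{w_0}$ for a word $w_0$ as in (2).

Given $Z$, let $g_1',\ldots,g_l'$ be as in the proposition. If $g_i'=g_i$ we put $h_i=g_i$. Otherwise $g_i'=e^{tY}$, and we put
$$h_i=f_1^{q\lceil tR\rceil}=e^{tY}e^{E_i},\qquad E_i=\frac{\lceil tR\rceil-tR}{R}\,Y.$$
Then $\|E_i\|\leq1/R$, and $h_1\cdots h_l=f_w$ for one of finitely many words $w$ as in (2). Statement (3) is now \eqref{steer equation}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\Lambda$ is not a single point. The maps $f_i$ preserve the affine hull of $\Lambda$. Restricting them to it does not decrease $D_+$ or $D_-$, because all eigenvalues have modulus less than $1$. It also does not increase $s$. So \eqref{hyp} is preserved, and we may assume that $\Lambda$ lies in no hyperplane. We number the maps so that $|\det A_1|=D_+$.

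Take $K=2N/D_-$ and $R=\lceil2P^6\rceil$, and let $\cF$ be the set of digits. We have $3K^3R\leq P^7$ and $K\leq(2/D_-)^{2n}$. Therefore
$$2Q\leq2K^{105N^5}\leq(2/D_-)^{210n^{11}+1}\leq(2/D_-)^s.$$
By \eqref{hyp} it follows that $D_+^Q\geq1-Q(1-D_+)\geq1/2$. So Lemma \ref{words} applies, and $P^2/R\leq r/2$.

Let $x_0$ be the fixed point of $f_{w_0}$, and let
$$V=\{e^Zx_0:Z\in\n,\ \|Z\|<r\},\qquad V'=\{e^Zx_0:Z\in\n,\ \|Z\|\leq r/2\}.$$
Evaluating the identity in Lemma \ref{words}(3) at $x_0$ gives $e^Zx_0=f_w(e^{Z'}x_0)$. Hence
\begin{equation}\label{covering}
V\subseteq\bigcup_{w\in\cW}f_w(V').
\end{equation}
By Lemma \ref{cover} we have $V\subseteq\Lambda$. All hypotheses of Lemma \ref{algebraic} now hold with $W=f_{w_0}$. So $\cZ$ is an analytic submanifold, and $h\mapsto hx_0$ is a submersion from $H$ to $\cZ$. The exponential map is a local diffeomorphism on $\{\|Z\|<r\}$, since $\|\ad Z\|<1$ there. Therefore $V$ is open in $\cZ$.

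Each $f_i$ normalises $H$, and so maps $\cZ$ onto itself. Thus the union of the sets $f_w(V)$ over all words $w$ is open in $\cZ$. It is also a dense subset of $\Lambda$. This proves (2). Statement (1) follows, because $\cZ=\R^d$ exactly when $\Lambda$ lies in no algebraic hypersurface.

For (3), suppose that $\cZ=\R^d$. Choose $\epsilon>0$ such that the closed ball $B(y,\epsilon)$ lies in $V$ for every $y$ in the compact set $V'$. If $\{\tilde f_i\}$ is close enough to $\Phi$, then for each of the finitely many $w\in\cW$ the map $f_w^{-1}\circ\tilde f_w$ moves the points of $V$ by at most $\epsilon$. By Brouwer's theorem the image of $B(y,\epsilon)$ under this map contains $y$. So $f_w(V')\subseteq\tilde f_w(V)$, and \eqref{covering} gives $V\subseteq\bigcup_{w\in\cW}\tilde f_w(V)$. The proof of Lemma \ref{cover} shows that $V$ lies in the attractor of $\{\tilde f_i\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{two}]
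Take $t=4^s$. It suffices to verify \eqref{hyp}. If $D_-\leq1/2$ then
$$1-D_+\leq1-D_+^t\leq D_-^t\leq D_-^{2s}\leq(D_-/2)^s.$$
If $D_->1/2$ we use $D_+^t\geq1/2$, which gives $1-D_+\leq(\log2)/t\leq4^{-s}\leq(D_-/2)^s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{classes}]
In each case $\Lambda$ lies in no hyperplane. We keep the notation of the proofs above, and use Lemma \ref{algebraic} to show that $\cZ=\R^d$.

(1) If $\cZ\neq\R^2$ then $\cZ$ is an irreducible curve. Choose $Z\in\n^-$ with $Zx_0\neq0$. Since $Z^3=0$, the set $\cZ$ contains the curve $t\mapsto x_0+tZx_0+\frac12t^2Z^2x_0$. So $\cZ$ is a line or a parabola, contrary to our assumption.

(2) Let $A$ be the linear part of $W$, and let $C$ be the linear part of some $Z\in\n^-$. Then $A^jCA^{-j}\to0$. If the maps are similarities, conjugation by $A$ preserves the Euclidean operator norm, so $C=0$. Suppose that the $A_i$ commute. The algebra $\n$ is spanned by the fields $\Ad(f_w)X$, and the linear part of $X$ is a power series in $A_1^q-I$. So $C$ commutes with $A$, and again $C=0$. In both cases $\exp(\n^-)x_0$ is an affine subspace. It contains $\Lambda$, and therefore equals $\R^d$.

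(3) The constant vector fields in $\n$ form a subspace of $\R^d$ that is invariant under every $A_i$. If this subspace is $\R^d$ then $\cZ=\R^d$. Otherwise it is zero, and $\n$ acts faithfully on $\R^d$ through its linear parts. The sum of the irreducible submodules of this action is invariant under every $A_i$, so the action is completely reducible. Hence $\n$ is reductive. No non-zero vector is annihilated by $\n$, because $H$ contains a contraction. The first cohomology of a reductive Lie algebra vanishes for every finite-dimensional completely reducible module with this property \cite{HoS}. This means that the vector fields in $\n$ have a common zero. By Lemma \ref{algebraic}(1), $\cZ$ is then a single point, which is a contradiction.
\end{proof}

\section{Proofs of the statements on fibres and digit frequencies}\label{applications}

\subsection{Proof of Theorem \ref{fibres}}
Fix $\beta\in(1,\frac{1+\sqrt5}2)$. Let $T_i(x)=\beta x-i$ for $i\in\{-1,1\}$, and let $\cO=[\frac{-1}{\beta+1},\frac1{\beta+1}]$. We say that a word $\omega=\omega_1\cdots\omega_k$ \emph{returns} $x$ if $(T_{\omega_k}\circ\cdots\circ T_{\omega_1})(x)\in\cO$. We need the following result \cite[Lemma 3.2 and Proposition 3.3]{Bak}.

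\begin{proposition}[Baker]\label{baker}
Every $x\in(\frac{-1}{\beta-1},\frac1{\beta-1})$ is returned by some word. Moreover there is an integer $n_\beta$ such that every $x\in\cO$ is returned by two words of length at most $n_\beta$, one with positive digit sum and one with negative digit sum.
\end{proposition}

Put $a=1/n_\beta$ and $K=2N$. Implied constants below depend only upon $\beta$ and $d$.
\medskip

\noindent\textbf{Step 1. Words with a prescribed average.} Let $x\in\cO$, $\gamma\in\{-a,a\}$ and $\lambda>0$. We claim that $x$ is returned by a word $\omega$ with
\begin{equation}\label{average}
\lambda\leq\len(\omega)\leq\lambda+n_\beta,\qquad\Big|\sum_j\omega_j-\gamma\len(\omega)\Big|\leq2n_\beta.
\end{equation}
To see this, append words from Proposition \ref{baker} until the length reaches $\lambda$. When the current value of $\sum_j\omega_j-\gamma\len(\omega)$ is at most $0$, use a word with positive digit sum. This changes the value by an amount in $[0,2n_\beta]$. Otherwise use a word with negative digit sum, which changes it by an amount in $[-2n_\beta,0]$. The claim follows.
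\medskip

\noindent\textbf{Step 2. Imitating two flows.} Let $|\cdot|$ be the Euclidean operator norm. After rescaling $\R^d$ we may assume that the translation parts are so small that $|f_{\pm1}-I|\leq2c$. For small $c$ we then have $f_i=e^{X_i}$ with $|X_i|\leq4c$. Let $R$ be a large integer, to be chosen in terms of $\beta$ and $d$, and take $c=(2KR)^{-2}$. Put
$$Y_\gamma=R^2\Big(\frac{1+\gamma}2X_1+\frac{1-\gamma}2X_{-1}\Big),\qquad\gamma\in\{-a,a\}.$$
Then $|Y_\gamma|\leq K^{-2}$. Apply Proposition \ref{steer} to $\cY=\{Y_{-a},Y_a\}$ and $\cG=\{e^{Y_{-a}},e^{Y_a}\}$. Solving for $X_{\pm1}$ shows that these fields lie in $\n$ and satisfy $\|X_{\pm1}\|\leq2n_\beta R^{-2}$.

Let $x\in\cO$, $\gamma\in\{-a,a\}$ and $t\in[1/2,2]$. Let $\omega$ satisfy \eqref{average} with $\lambda=tR$. Then
$$\sum_j\|X_{\omega_j}\|=O(R^{-1}),\qquad\Big\|\sum_jX_{\omega_j}-\frac tRY_\gamma\Big\|=O(R^{-2}).$$
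Lemma \ref{bch}, applied to the product $e^{-tY_\gamma/R}f_\omega$, gives $f_\omega=e^{tY_\gamma/R}e^E$ with $\|E\|=O(R^{-2})$.

Now concatenate $R$ such words, each chosen for the point of $\cO$ at which the previous one ends. Move the errors to the right, using $\|\Ad(e^{\tau Y_\gamma})\|\leq e^{2P}$ for $|\tau|\leq2$, and apply Lemma \ref{bch} once more. We obtain a non-empty word $\omega'$ that returns $x$ and satisfies
\begin{equation}\label{imitate}
f_{\omega'}=e^{tY_\gamma}e^{E'},\qquad\|E'\|=O(R^{-1}).
\end{equation}
We fix $R$ so large that these applications of Lemma \ref{bch} are valid and $\|E'\|\leq P^{-6}/2$.
\medskip

\noindent\textbf{Step 3. The covering.} Let $x\in\cO$ and $\|Z\|\leq r$. Every factor $g_i'$ in Proposition \ref{steer} has the form $e^{tY_\gamma}$ with $t\in[1/2,2]$. We imitate these factors one after another using \eqref{imitate}. This gives a non-empty word $w$ that returns $x$ and satisfies
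\begin{equation}\label{fibre step}
e^ZW=f_we^{Z'},\qquad\|Z'\|\leq r/2.
\end{equation}
Iterating \eqref{fibre step} from $Z=0$, we can write $W^j=f_ve^{Z_j}$ with $\len(v)\geq j$ and $\|Z_j\|\leq r$. So the linear part of $W$ has spectral radius less than $1$. Let $y_0$ be the fixed point of $W$, and let $V=\{e^Zy_0:\|Z\|<r\}$.

By \eqref{fibre step}, every point of $\cO\times V$ lies in $S_w(\cO\times V)$ for some non-empty word $w$. Lemma \ref{cover} gives $\cO\times V\subseteq\Lambda_\beta$, and in particular $V\subseteq\Lambda$. The group generated by $\exp\n$ contains $f_{-1}$, $f_1$ and $W$, so Lemma \ref{algebraic} applies. Since $\cZ=\R^d$, the set $V$ is open, as in the proof of Theorem \ref{main}. Thus $\Lambda_\beta$ has non-empty interior.

Finally, every $x\in(\frac{-1}{\beta-1},\frac1{\beta-1})$ is returned by some word $\omega$, and then $f_\omega(V)\subseteq\Lambda_\beta^x$. \qed

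\subsection{Proof of Theorem \ref{freq}}
Take
$$K=4N,\qquad J=\lceil N^2/\varepsilon\rceil,\qquad R=P^{J+6},\qquad Q=(3K^3R)^N,\qquad T=QR.$$
Choose $c>0$ with $(1-c)^T\geq1/2$. Then Lemma \ref{words} applies with $\cF$ equal to the set of all non-empty words of length at most $T$. The resulting word $w_0$ has length at most $N^2T$. As in the proof of Theorem \ref{main}, Lemma \ref{algebraic} applies. It shows that $\n z=\R^d$ for every $z\in\R^d$.

Let $v$ be any word of length $JT$. Then $\|\Ad(f_v^{-1})\|\leq P^J$. So for $\|Z\|\leq r$, Lemma \ref{words}(3) gives $w\in\cW$ such that
\begin{equation}\label{filler}
e^Zf_{w_0v}=f_{wv}\,e^{Z'},\qquad\|Z'\|\leq P^{J+2}/R=r.
\end{equation}
Let $v_1,v_2,\ldots$ be words of length $JT$. We call $w_0v_1w_0v_2\cdots$ a \emph{reference sequence}. Let $z$ be the point that it codes, and let $\|Z_0\|\leq r$. Repeated use of \eqref{filler} gives $w_j\in\cW$ and $Z_j\in\n$ with $\|Z_j\|\leq r$ such that
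\begin{equation}\label{shadow}
e^{Z_0}f_{w_0v_1\cdots w_0v_j}=f_{w_1v_1\cdots w_jv_j}\,e^{Z_j}.
\end{equation}
Evaluating at $0$ and letting $j\to\infty$, we see that $w_1v_1w_2v_2\cdots$ is a coding of $e^{Z_0}z$.

The two words in \eqref{shadow} contain each digit other than $1$ equally often. Let $\Delta_j$ be the number of copies of $1$ on the right minus the number on the left. Taking determinants gives
$$|\det A_1|^{\Delta_j}=e^{\tr Z_0-\tr Z_j},$$
so $\Delta_j$ is bounded. Hence our coding of $e^{Z_0}z$ has a frequency vector if and only if the reference sequence does, and the two vectors then agree.

Let $p$ be a probability vector with $\min_ip_i\geq\varepsilon$, and let $k_i$ be the number of occurrences of $i$ in $w_0$. Since $k_i\leq N^2T\leq\varepsilon JT$, the numbers
$$p_i'=\frac{p_i(\len(w_0)+JT)-k_i}{JT}$$
form a probability vector. If $v_1v_2\cdots$ has frequency vector $p'$, then the reference sequence has frequency vector $p$. Since $m\geq2$, we can also choose $v_1v_2\cdots$ with no frequency vector, and then the reference sequence has none. Neither property is affected by changing finitely many $v_j$.

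Fix a point $z_*$ coded by a reference sequence. Since $\n z_*=\R^d$, there is an open neighbourhood $O_0$ of $z_*$ whose points all have the form $e^Zz_*$ with $\|Z\|\leq r/4$. By Lemma \ref{bch}, any two points $x,z\in O_0$ satisfy $x=e^{Z_0}z$ for some $\|Z_0\|\leq r$. After changing finitely many $v_j$, any reference sequence codes a point $z\in O_0$. So every $x\in O_0$ has all the required codings. The same is true of every point of $O=\bigcup_wf_w(O_0)$, and this is an open set with closure $\Lambda$. \qed

\section{Two explicit examples}\label{examples}

Our first example shows the uniformity in Theorem \ref{main}. For $\lambda,\gamma\in(0,1)$ consider the planar maps
$$f_i(x,y)=(\lambda x+i,\ \gamma y+2i\lambda x+1),\qquad i\in\{-1,1\}.$$
They are contractions for a suitable norm, and their linear parts do not commute. If $\gamma=\lambda^2$ they preserve the parabola $y=x^2$, so $\Lambda$ has empty interior however close $\lambda$ is to $1$.

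Suppose that $\gamma\neq\lambda^2$. If $\Lambda$ lay in a line or a parabola, that curve would be invariant. The only common eigendirection of the linear parts is vertical, and $\Lambda$ lies in no vertical line. So the curve would be a parabola $y=a_2x^2+a_1x+a_0$ with $a_2\neq0$. Comparing coefficients of $x^2$ gives $\gamma=\lambda^2$, a contradiction. By Corollary \ref{classes}, whenever $\lambda\gamma\geq1-4^{-s(2)}$ the attractor has non-empty interior if and only if $\gamma\neq\lambda^2$.

Our second example is the direct generalisation of the family in \cite{Bak}. Given numbers $\beta_{i,j}>1$, let
$$f_i(y_1,\ldots,y_d)=\Big(\frac{y_1+i}{\beta_{i,1}},\ldots,\frac{y_d+i}{\beta_{i,d}}\Big),\qquad i\in\{-1,1\}.$$
If two of the pairs $(\beta_{-1,j},\beta_{1,j})$ coincide, then two coordinates agree on $\Lambda$. Suppose that the pairs are distinct. Then the linear parts generate the algebra of all diagonal matrices. The difference of the two fixed points has no zero coordinate, so $\Lambda$ lies in no hyperplane. If the $\beta_{i,j}$ are close to $1$, Corollary \ref{classes} shows that $\Lambda$ has non-empty interior, and Theorem \ref{fibres} applies.

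We conclude that for $\beta\in(1,\frac{1+\sqrt5}2)$, and for all $\beta_{i,j}$ close enough to $1$ in terms of $\beta$ and $d$, the set $\Lambda_\beta\subseteq\R^{d+1}$ has non-empty interior if and only if the $d$ pairs are distinct. In that case every fibre over $(\frac{-1}{\beta-1},\frac1{\beta-1})$ contains a ball.

\section{Remarks}

\begin{remark}
A condition in terms of $D_+$ and $D_-$ cannot have a much weaker form than \eqref{hyp}. Two maps with $D_++D_-<1$ have an attractor of zero volume, and in general this attractor lies in no algebraic hypersurface. So $1-D_+$ must be bounded by a power of $D_-$. What is the smallest exponent that works in the plane?
\end{remark}

\begin{remark}
Corollary \ref{two} does not extend to three maps with the condition $\sum_i|\det A_i|^t\geq1$. On the line, take the maps $\lambda x$, $\lambda^2x$ and $\kappa x+1$ with $\lambda,\kappa>0$ and $\lambda+\kappa<1$. The second map is redundant, so the attractor is a Cantor set. However, for any given $t$ we have $\lambda^t+\lambda^{2t}\geq1$ when $\lambda$ is close to $1$.
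\end{remark}

\begin{remark}
When all determinants are equal, \eqref{hyp} requires them to be exponentially close to $1$ in terms of $d$. For equal linear parts Theorem \ref{HS} is therefore far stronger numerically. One source of loss is the pigeonhole argument in Lemma \ref{words}, since a rotation can take exponentially long to return near the identity. Does statement (1) of Theorem \ref{main} hold whenever $|\det A_i|\geq1-(2d)^{-C}$ for all $i$, with $C$ an absolute constant?
\end{remark}

\begin{remark}
Our argument constructs codings one point at a time, and gives no upper bound on how many codings a point has. It therefore says nothing about the absolute continuity of self-affine measures. An analogue of Theorem \ref{main} for these measures would include the absolute continuity of all Bernoulli convolutions with parameter close to $1$.
\end{remark}

\end{document}
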